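\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\lv}{\mathfrak{l}}
\newcommand{\Sy}{\mathfrak{S}}

\begin{document}

\title[The CDSW conjecture and Feigin's conjecture]
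{On the Cachazo-Douglas-Seiberg-Witten conjecture and
Feigin's conjecture for the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Cachazo-Douglas-Seiberg-Witten (CDSW) conjecture describes one diagonal
of the cohomology of the current algebra $\g[x,y]$ of a simple Lie algebra
$\g$. An older conjecture of Feigin predicts generators for all of this
cohomology: over $H^*(\g)$, they should be the derivatives of the CDSW
element $S$.

We show that Feigin's conjecture is false for $sl_n[x,y]$ for every $n\ge 3$.
For classical Lie algebras of large rank, the classes which it misses are,
on a logarithmic scale, nearly as numerous as those which it predicts.
We also prove, uniformly for all $\g$, that the conjecture is true along the
upper edge of the cohomology, and we find all relations there. This edge is
the algebra of functions on the arc space of $S^g=0$, where $g$ is the dual
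Coxeter number. The CDSW conjecture is the lowest weight part of this
statement.
\end{abstract}

\maketitle

\section{The conjectures of CDSW and Feigin}

Throughout, $\g$ denotes a complex simple Lie algebra of rank $r$, with
Cartan subalgebra $\h$, highest root $\theta$ and half sum of positive roots
$\rho$. The invariant form is normalized by $(\theta,\theta)=2$, so the dual
Coxeter number is $g=(\rho,\theta)+1$.

Take two odd $\g$-valued variables $X,Y$. Let $A$ be the quotient of the
algebra $\wedge(\g\oplus\g)$ of polynomials in them by the relations
$\{X,X\}=\{X,Y\}=\{Y,Y\}=0$, and put $S=(X,Y)$. The CDSW conjecture says that
\begin{equation}\label{cdsw}
A^\g=\C[S]/(S^g).
\end{equation}
The classical types were treated in [CDSW,W,E], and $G_2$ in [EK]. Kumar [Ku]
proved uniformly that $S$ generates $A^\g$. Cederwall and Ferretti [CF]
finished the proof of (\ref{cdsw}) by settling the exceptional types.

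The algebra $A^\g$ is a small part of a much larger one. Let
$\m=(x,y)\subset\C[x,y]$, and let
$$
H=H^*(\g[x,y],\g)
$$
be the cohomology of the complex $(\wedge(\g\otimes\m)^*)^\g$. Here and below,
duals of graded spaces are graded duals. We write $H^d_{k,l}$ for the part of
cohomological degree $d$ and weight $(k,l)$, i.e.\ of degree $k$ in $x$ and
$l$ in $y$. Regard $X,Y$ as the coordinates on $\g x$ and $\g y$. The
relations of $A$ are then the differentials of the coordinates on
$\g x^2$, $\g xy$, $\g y^2$, so
$$
A^\g=\bigoplus_{k,l}H^{k+l}_{k,l}.
$$
In gauge theory, passing from $A^\g$ to $H$ means allowing derivatives of the
gaugino fields $X,Y$; see [KLM].

Define 2-cocycles $S_{ab}$ of weight $(a+1,b+1)$ by
$$
\sum_{a,b\ge0}S_{ab}(\xi,\eta)\,x^ay^b=
(\partial_x\xi,\partial_y\eta)-(\partial_y\xi,\partial_x\eta),
\qquad \xi,\eta\in\g[x,y],
$$
and set $S(x,y)=\sum S_{ab}x^ay^b$. Then $S_{00}=S$, and $a!\,b!\,S_{ab}$ is
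the derivative $\partial_x^a\partial_y^bS$ for the action of translations on
$H$. Let $\F$ be the polynomial algebra in the symbols $S_{ab}$, and let
$\Phi:\F\to H$ be the resulting homomorphism.

Feigin [F] conjectured that for a smooth commutative algebra $\mathcal O$, the
cohomology of $\g\otimes\mathcal O$ is generated by certain explicit classes,
made from the invariant polynomials on $\g$ and the cyclic homology of
$\mathcal O$; we follow the formulation in [T2, Section 3]. This holds for
smooth affine curves. For the plane one has $H^*(\g[x,y])=H^*(\g)\otimes H$.
By the Poincar\'e lemma, Feigin's classes are then the generators of $H^*(\g)$
and the $S_{ab}$. So his conjecture takes the following form, which contains
Kumar's theorem.

\begin{conjecture}[Feigin]\label{feigin}
The map $\Phi$ is surjective. In particular, $H$ vanishes in odd degrees.
\end{conjecture}

Teleman [T2] observed that $\Phi$ is not injective for $sl_2$. He recorded
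Conjecture \ref{feigin} as open, and noted that he knew of no conjecture for
the relations. More recently, Chang and Lin [CL] found classes outside the
analogous subalgebra when three odd variables are adjoined to $x,y$. Khan [Kh]
computed the cohomology of $sl_2[x,y]/(x^2)$, and the paper [KLM] gives the
first terms of the Euler characteristic of $H$ in types $B$ and $C$. To our
knowledge, Conjecture \ref{feigin} has not been proved or disproved for any
$\g$.

\section{New results}

Our main result is that Conjecture \ref{feigin} is false.

\begin{theorem}\label{odd}
Let $\g=sl_n$ with $n\ge3$. Then $H^d_{n+2,n+2}\ne0$ for some odd
$d\le 2n+3$.
\end{theorem}

The failure is neither small nor special to type $A$. For a space $U$ graded
by weight, put $|U|_\beta=\sum\dim U_{k,l}\,e^{-\beta(k+l)}$. One has
$\beta^2\log|\F|_\beta\to\zeta(3)$ as $\beta\to0^+$.

\begin{theorem}\label{large}
Let $\g$ be of type $A$, $B$, $C$ or $D$, and let its rank $r$ be sufficiently
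large. Then
$$
\liminf_{\beta\to0^+}\ \beta^2\log|H^{\rm odd}|_\beta\ \ge\
\zeta(3)\left(1-\frac{10^4}{r^2}\right).
$$
\end{theorem}

On the other hand, $H$ has an upper edge along which Feigin's prediction is
correct for every $\g$, and along which all relations follow from the CDSW
relation. Let $\J\subset\F$ be the ideal generated by the coefficients of
$S(x,y)^g$.

\begin{theorem}\label{edge}
Let $\g$ be any simple Lie algebra.

(i) $H^d_{k,l}=0$ if $d>2\min(k,l)$.

(ii) The map $\Phi$ induces an isomorphism of algebras
$$
\C[S_{00},S_{01},S_{02},\dots]\big/
\big(\text{coefficients of }S(0,y)^g\big)\ \cong\
\bigoplus_{k,l}H^{2k}_{k,l}.
$$

(iii) The kernel of $\Phi$ contains $\J$, and coincides with $\J$ on
polynomials of degree $\le g$ in the $S_{ab}$.
\end{theorem}

\begin{corollary}
The isomorphism (\ref{cdsw}) holds for every $\g$, by a uniform argument.
\end{corollary}

\begin{proof}
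By (i), $H^{k+l}_{k,l}=0$ for $k\ne l$. By (ii), $H^{2k}_{k,k}$ is spanned by
$S^k$, which vanishes exactly when $k\ge g$.
\end{proof}

The Hilbert series of the algebra in (ii) is known [BMS]. It is the product
side of one of Gordon's identities, so for every $\g$
$$
\sum_{k,l}\dim H^{2k}_{k,l}\,q^l=
\prod_{j\ge1,\ j\not\equiv0,\pm g\ ({\rm mod}\ 2g+1)}(1-q^j)^{-1}.
$$

Theorem \ref{edge} is proved in Sections 3 and 4. We view the homology of
$\g[y]$ with adjoint coefficients as a coherent sheaf on a configuration space,
factorize it away from the small diagonal, and control the small diagonal by a
depth argument. This is the strategy used for $sl_2$ in [Kh], whose main
theorem gives the $sl_2$ case of (i) and (ii) for the quotient
$\C[x,y]/(x^2)$. What makes it work for all $\g$ is Proposition \ref{bound},
which also shows that the only new relation appears when $g$ points collide.
Theorems \ref{odd} and \ref{large} are proved in Sections 5 and 6. In both
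cases we show that the image of $\Phi$ is larger than the Euler characteristic
of $H$.

{\bf Remark.} The plane is a retract of any affine space of dimension at least
two. Hence Feigin's conjecture for $sl_n$, $n\ge3$, fails for all these spaces.
In the terminology of supersymmetric gauge theory (see [KLM]), the classes in
Theorem \ref{odd} are fortuitous operators built from gauginos and their
derivatives alone.

{\bf Remark.} We do not construct explicit odd cocycles. We also do not decide
Conjecture \ref{feigin} for $sl_2$, for the exceptional algebras, or for the
remaining classical algebras of small rank.

\section{Homology of $\g[y]$ with adjoint coefficients}

For a Lie algebra $\mathfrak a$ and a module $M$, let
$C(\mathfrak a;M)=\wedge\mathfrak a\otimes M$ be the standard chain complex.
Let $\uu=y\g[y]$. If $M$ is a $\g[y]$-module which is a sum of finite
dimensional $\g$-modules, put
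$$
C(M)=C(\uu;M)_\g=(\wedge(\g[y]/\g)\otimes M)_\g ,
$$
where the subscript denotes coinvariants. The second description shows that
this construction commutes with translations of $y$. The comultiplication of
$\wedge\uu$ gives coassociative chain maps
$\Delta:C(M\otimes M')\to C(M)\otimes C(M')$.

Let $R_k=\C[y_1,\dots,y_k]$ and $K_k=C(\g[y]^{\otimes k})$. Since
$\g[y]^{\otimes k}=\g^{\otimes k}\otimes R_k$, this is a complex of free
$R_k$-modules, graded by the total degree in $y$. Its fiber at $a\in\C^k$ is
$C(\g(a_1)\otimes\dots\otimes\g(a_k))$, where $V(a)$ denotes the evaluation
module at $a$. The map $\xi\otimes z\mapsto(\xi',z)$ is an $R_1$-valued
1-cocycle on $K_1$. Its $k$-fold cup product is, up to sign, the cocycle
$$
\sigma_k(\xi_1\wedge\dots\wedge\xi_k\otimes z_1\otimes\dots\otimes z_k)=
\det\big((\xi_i'(y_j),z_j(y_j))\big)_{i,j}.
$$
It gives an $R_k$-linear map $\sigma_k:H_k(K_k)\to R_k$, which lowers the
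degree by $k$ and is $\Sy_k$-equivariant up to the sign character.

Let $I_k\subset R_k$ be the ideal of polynomials that vanish whenever $g$ of
the coordinates are equal. Thus $I_k=R_k$ for $k<g$.

\begin{theorem}\label{points}
One has $H_i(K_k)=0$ for $i>k$, and $\sigma_k$ is an isomorphism of
$H_k(K_k)$ onto $I_k$.
\end{theorem}

We first recall the theorem of Garland and Lepowsky [GL] (see also [K2]). Let
$W$ be the Weyl group, and let $\widehat W$ be the group generated by the
reflections of $\h^*_{\mathbb R}$ in the hyperplanes $(\alpha,v)\in g\Z$, where
$\alpha$ is a root. Then $\widehat W=gQ^\vee\rtimes W$, where $Q^\vee$ is the
lattice spanned by the long roots. The fundamental alcove is given by
$(\alpha_i,v)>0$ for $1\le i\le r$ and $(\theta,v)<g$. The only integral
weight inside it is $\rho$. The theorem says that $H_*(\uu)$ is the
multiplicity free sum of the irreducible $\g$-modules $V_\lambda$ with
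$\lambda+\rho\in\widehat W\rho$, and that $V_\lambda$ has homological degree
$\ell(\lambda)$ and $y$-degree $d(\lambda)$, where
$$
\ell(\lambda)=\sum_{\alpha>0}
\left\lfloor\frac{(\lambda+\rho,\alpha)}{g}\right\rfloor,
\qquad d(\lambda)=\frac{(\lambda,\lambda+2\rho)}{2g}.
$$
Since $\uu$ lies in positive degrees, $\ell(\lambda)\le d(\lambda)$.

\begin{proposition}\label{bound}
Let $k\ge2$, and suppose that $V_\lambda$ occurs both in $H_*(\uu)$ and in
$\g^{\otimes k}$. Then $\ell(\lambda)\le2k-2$. If $\ell(\lambda)=2k-2$ and
$d(\lambda)\ge2k-1$, then $k=g$ and $d(\lambda)=2k-1$.
\end{proposition}

\begin{proof}
Since $\lambda\le k\theta$ in the dominance order, we have
$(\lambda,\rho)\le k(g-1)$ and
\begin{equation}\label{dbound}
d(\lambda)\le d(k\theta)=k+k(k-1)/g .
\end{equation}
Write $\lambda+\rho=g\mu+w\rho$ with $\mu\in Q^\vee$, $w\in W$. Let $\Gamma$ be
the set of positive roots $\alpha$ with $(w\rho,\alpha)<0$, and let
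$\nu=\rho-w\rho=\sum_{\alpha\in\Gamma}\alpha$. Since $0<|(w\rho,\alpha)|<g$ for
every root $\alpha$, we get $\ell(\lambda)=2(\mu,\rho)-|\Gamma|$. Now
$g\mu=\lambda+\nu$ and $2(\nu,\rho)=(\nu,\nu)$, so
$$
g\,\ell(\lambda)=2(\lambda,\rho)+(\nu,\nu)-g|\Gamma|.
$$
By the Cauchy-Schwarz inequality,
$$
(\nu,\nu)^2=\Big(\sum_{\alpha\in\Gamma}(\alpha,\nu)\Big)^2
\le|\Gamma|\sum_{\alpha>0}(\alpha,\nu)^2=g|\Gamma|\,(\nu,\nu).
$$
Hence $(\nu,\nu)\le g|\Gamma|$, and therefore
\begin{equation}\label{lbound}
\ell(\lambda)\le2(\lambda,\rho)/g\le2k-2k/g .
\end{equation}
If $k>g$, then (\ref{lbound}) gives $\ell(\lambda)<2k-2$. If $k=g$, the two
bounds give $\ell(\lambda)\le2k-2$ and $d(\lambda)\le2k-1$. If $k<g$, then
(\ref{dbound}) gives $\ell(\lambda)\le d(\lambda)<2k-1$.
\end{proof}

The next statement is a form of Teleman's factorization theorem [T1]. Since we
need it for the particular map $\Delta$, we include a proof. It uses the
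reflection argument of Demazure [D].

\begin{proposition}\label{fact}
Let $M$ and $M'$ be tensor products of finite dimensional evaluation modules at
the points of two disjoint finite subsets of $\C$. Then
$\Delta:C(M\otimes M')\to C(M)\otimes C(M')$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
By coassociativity, it suffices to split off one point at a time. After a
translation we may assume that $M=V(0)$. Then $M'$ is a module over
$\g[y,y^{-1}]$.

Let $\n=\n_+\oplus\uu$, and let $\bb=\h\oplus\n$ be the Iwahori subalgebra of
$\g[y,y^{-1}]$. Let $\p=\lv\oplus\vv$ be $\bb$, or $\g[y]$, or one of the
minimal parabolic subalgebras $\p_0,\dots,\p_r$, with its standard Levi
decomposition. Comultiplication gives a map of complexes of $\lv$-modules
$$
\Delta_\p:C(\vv;M')\to C(\vv;\C)\otimes C(\vv;M')_{\lv}.
$$
Let $D_\p$ be its cone. All these $\lv$-modules are sums of finite dimensional
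irreducible ones.

Put $\e=\lv\cap\n$. Then $\n=\e\ltimes\vv$, so
$C(\n;M')=C(\e;C(\vv;M'))$. By Kostant's theorem [K1], for an irreducible
finite dimensional $\lv$-module $U$, the zero weight occurs in $H_*(\e;U)$
only for trivial $U$, and then only in $H_0$. Thus the projection
$\pi:C(\n;M')_\h\to C(\vv;M')_{\lv}$ is a quasi-isomorphism. The composition
$(1\otimes\pi)\Delta_\bb$ is the map $C(\e;\Delta_\p)$. Hence, as
$\h$-modules,
\begin{equation}\label{cone}
H_*(D_\bb)\cong H_*(\e;H_*(D_\p)).
\end{equation}

Take $\p=\p_i$. Then $\e$ is one dimensional, of $\h$-weight $\alpha_i$, where
$\alpha_0=-\theta$. Let $s_i\in W$ be the reflection in $\alpha_i$. If $U$ has
highest weight $\nu$, then $H_*(\e;U)$ has two distinct weights, $s_i\nu$ and
$\nu+\alpha_i$. They are exchanged by $\mu\mapsto s_i\mu+\alpha_i$. In terms of
$\rho-\mu$, this map is the reflection in the $i$-th wall of the fundamental
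alcove. So by (\ref{cone}), the set of all $\rho-\mu$, where $\mu$ is a weight
of $H_*(D_\bb)$, is stable under $\widehat W$ and avoids the walls. If it is
nonempty, it must contain $\rho$.

However, $\Delta_\bb$ is a quasi-isomorphism in weight zero. Indeed,
$H_*(\n)_\h=H_*(\uu)_\g=\C$, and the composition of $\Delta_\bb$ with the
counit of the first factor is the identity in weight zero. Thus $D_\bb$ is
acyclic. By (\ref{cone}), so is $D_{\g[y]}$. It remains to tensor
$\Delta_{\g[y]}$ with $V$ and take $\g$-coinvariants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
Let $J_k\subset R_k$ be the image of $\sigma_k$ on $H_k(K_k)$.

{\it Step 1. A finite model.} The derivation $d/dy$ gives a locally nilpotent
operator $T$ on $K_k$. It commutes with the differential, and
$[T,y_j]=1$ for all $j$. The cocycle $\sigma_k$ intertwines $T$ with
$\sum\partial/\partial y_j$. Hence $K_k=K'\otimes\C[y_k]$, where
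$K'=\ker T\cong K_k/y_kK_k$ is a complex of graded free modules over
$$
R'=\C[y_1-y_k,\dots,y_{k-1}-y_k].
$$
Likewise $\sigma_k$ is obtained by extension of scalars from
$\sigma':H_k(K')\to R'$, and $J_k=J'R_k$, where $J'$ is the image of
$\sigma'$. The small diagonal of $\C^k$ corresponds to the origin of
${\rm Spec}\,R'$.

The complex $K'$ is homotopy equivalent to a minimal complex $P$ of graded free
$R'$-modules, and
$$
P_i\otimes_{R'}\C=H_i(K'\otimes_{R'}\C)=(H_i(\uu)\otimes\g^{\otimes k})_\g .
$$
So $P$ is a finite complex of finitely generated modules. For $k\ge2$ we have
$P_i=0$ for $i>2k-2$, by Proposition \ref{bound}.

For $k=1$, the homology of $K'$ is spanned by the class of
$\sum e_ay\otimes e^a$, where $e_a,e^a$ are dual bases of $\g$. The value of
$\sigma'$ on it is $\dim\g$. This proves the theorem for $k=1$.

{\it Step 2. Vanishing and injectivity.} We argue by induction on $k\ge 2$. Let
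$a\in\C^k$ lie off the small diagonal. After a permutation, $a=(a',a'')$, where
$a'\in\C^{k'}$ and $a''\in\C^{k''}$ have no common coordinate and $k',k''>0$.
By Proposition \ref{fact}, the map $\Delta:K_k\to K_{k'}\otimes K_{k''}$ is a
quasi-isomorphism on the fiber at $a$. By Step 1 and Nakayama's lemma, it is a
quasi-isomorphism near $a$. Also
$\sigma_k=\pm(\sigma_{k'}\otimes\sigma_{k''})\Delta$. The induction hypothesis
therefore shows that $\ker\sigma'$, and $H_i(P)$ for $i>k$, have finite length.
It also shows that
\begin{equation}\label{local}
J_k=J_{k'}\otimes J_{k''}\quad\text{near }a.
\end{equation}

For a graded $R'$-module $M$, write $\Tor_j(M)=\Tor_j^{R'}(M,\C)$. By the
Koszul resolution, $\Tor_{k-1}(M)$ is the socle of $M$, with degrees raised by
$k-1$. Let $s\ge k$ be minimal such that $H_i(P)=0$ for $i>s$, and let $Q$ be
the cokernel of $P_{s+1}\to P_s$. Then $P_{\ge s}$ is a minimal resolution of
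$Q$, so $\Tor_j(Q)=P_{s+j}\otimes\C$. Since $s+k-1>2k-2$, the socle of $Q$ is
zero. Thus $H_s(P)\subset Q$ has no nonzero submodule of finite length. It
follows that $s=k$ and that $\sigma'$ is injective.

{\it Step 3. The image.} Let $k\ge 2$. The module $Q/H_k(P)$ embeds in
$P_{k-1}$, so its socle is zero. The long exact sequences of $\Tor$ give
injections
$$
\Tor_{k-1}(R'/J')\hookrightarrow\Tor_{k-2}(J')\cong\Tor_{k-2}(H_k(P))
\hookrightarrow\Tor_{k-2}(Q)=P_{2k-2}\otimes\C ,
$$
where the middle isomorphism raises degrees by $k$. Hence an element of degree
$e$ in the socle of $R'/J'$ gives an element of degree $e+2k-1$ in
$(H_{2k-2}(\uu)\otimes\g^{\otimes k})_\g$. By Proposition \ref{bound}, this
forces $k=g$ and $e=0$.

So for $k\ne g$ the ideal $J_k$ is determined by its restriction to the
complement of the small diagonal, where it is given by (\ref{local}). By
induction, $J_k=R_k$ for $k<g$. For $k=g$, the module $R'/J'$ has finite length
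and its socle lies in degree $0$. Thus $J_g$ is either $R_g$ or the ideal $I_g$
of the small diagonal.

Suppose that $J_g=R_g$. Then induction gives $J_k=R_k$ for all $k$. But a
homogeneous cycle on which $\sigma_k$ equals $1$ has degree $k$, so it lies in
$(\wedge^k(\g y)\otimes\g^{\otimes k})_\g$. This space is zero for $k>\dim\g$,
a contradiction. Hence $J_g=I_g$.

Finally, the ideals $I_k$ also satisfy (\ref{local}). For $k>g$ they too are
determined by their restrictions to the complement of the small diagonal,
because they are radical and the small diagonal is not a component of their
zero set. So $J_k=I_k$ for all $k$.
\end{proof}

\section{The upper edge}

We now prove Theorem \ref{edge}, working with the dual chain complex
$(\wedge(\g\otimes\m))_\g$. For a cycle $c$ of degree $2m$, let
$$
\Phi^*(c)=\langle S(x_1,y_1)\cdots S(x_m,y_m),\,c\rangle .
$$
This is a symmetric polynomial in $m$ points of the plane. The space of all
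such polynomials is dual to the space $\F_m$ of polynomials of degree $m$ in
the $S_{ab}$, and $\Phi^*$ is the transpose of $\Phi$. The annihilator of
$\J\cap\F_m$ consists of the symmetric polynomials that vanish whenever $g$ of
the points coincide. The same description applies in one variable.

Put $U=x\C[x]$, so that $\g\otimes\m=\uu\ltimes(\g[y]\otimes U)$. Filter the
chain complex by the number $m$ of factors from $\g[y]\otimes U$. The resulting
spectral sequence is finite in each weight, and its first page is
$$
E^1_{m,i}=H_i\big(C(\wedge^m(\g[y]\otimes U))\big)
=\big(H_i(K_m)\otimes U^{\otimes m}\otimes\sgn\big)^{\Sy_m}.
$$
Identify $U$ with $\C[x]$ by means of $d/dx$. By Theorem \ref{points},
$E^1_{m,i}=0$ for $i>m$, and $\sigma_m$ gives an isomorphism
\begin{equation}\label{top}
E^1_{m,m}\cong\big(I_m\otimes\C[x_1,\dots,x_m]\big)^{\Sy_m}.
\end{equation}
All differentials out of $E_{m,m}$ have zero target. So every element of
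$E^1_{m,m}$ is the leading term of a cycle $c$ of degree $2m$.

The cocycle $S(x,y)$ vanishes on $\wedge^2\uu$. Hence only the leading term of
$c$ contributes to $\Phi^*(c)$, and each factor $S(x_j,y_j)$ pairs one factor
from $\g[y]\otimes U$ with one from $\uu$. For $z\in\g[y]$, $f\in U$ and
$\xi\in\uu$ we have $S(x,y)(zf,\xi)=(z,\xi')f'(x)$. Therefore, up to a nonzero
constant, $\Phi^*(c)$ is the image of the leading term of $c$ under
(\ref{top}).

Consider the part of degree $k$ in $x$. There $m\le k$, so $E^1_{m,i}=0$ for
$m+i>2k$. Together with the symmetry between $x$ and $y$, this proves (i). In
total degree $2k$ the only term is $E^1_{k,k}$, and no differential reaches it.
By (\ref{top}), $\Phi^*$ identifies this homology with $I_k^{\Sy_k}$. This is
the dual of (ii).

By (ii), $\Phi(S^g)=0$. Applying translations, we get $\J\subset\ker\Phi$. If
$m<g$, then (\ref{top}) shows that the image of $\Phi^*$ contains all symmetric
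polynomials in $m$ points. If $m=g$, it contains the symmetric elements of the
ideal $(y_i-y_j)$, and by symmetry those of the ideal $(x_i-x_j)$. Since taking
invariants is exact, it contains all symmetric polynomials that vanish when the
$g$ points coincide. This proves (iii).
\qed

\section{An odd class for $sl_n$}

Let $Z_\g=\sum(-1)^d\dim H^d_{k,l}\,p^kq^l$. Computing it on cochains, we get
\begin{equation}\label{molien}
Z_\g=\int_G\exp\Big(\sum_{m\ge1}\frac{f_m}{m}\chi(u^m)\Big)du,
\qquad f_m=1-\frac1{(1-p^m)(1-q^m)} .
\end{equation}
Here $G$ is a compact group with complexified Lie algebra $\g$, and $\chi$ is
its adjoint character. We use the same formula for $gl_n$. Let
$Z_\F=\prod_{a,b\ge1}(1-p^aq^b)^{-1}$ be the Hilbert series of $\F$, and put
$z=pq$.

\begin{proposition}\label{euler}
Let $n\ge3$. Modulo terms of total degree greater than $2n+4$ in $p,q$,
$$
Z_{sl_n}\equiv Z_\F\cdot
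\left(1-z^n\,\frac{(1-pz)(1-qz)}{(1-p)(1-q)(1-z^2)}\right).
$$
\end{proposition}

The correction term here is the first term of Murthy's expansion of unitary
matrix integrals [M]. We derive it together with the error bound that we need.

\begin{proof}
Let $\pi_m$ be the power sums and $s_\lambda$ the Schur functions. Let $F$ be
the endomorphism $\pi_m\mapsto f_m\pi_m$ of the ring of symmetric functions,
and let $c_\lambda$ be its diagonal matrix element at $s_\lambda$. Thus
$$
c_\lambda=\frac1{|\lambda|!}\sum_{\tau\in\Sy_{|\lambda|}}
\chi^\lambda(\tau)^2\prod_{\text{cycles }\kappa\text{ of }\tau}f_{|\kappa|},
$$
where $\chi^\lambda$ is the character of the irreducible representation
$L_\lambda$ of the symmetric group. In particular, $c_\lambda$ is unchanged by
transposing $\lambda$, and it has no terms of total degree less than
$|\lambda|$. For $U(n)$ one has $\chi(u^m)=|\Tr u^m|^2$. So (\ref{molien}) and
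the orthogonality of characters give
$$
Z_{gl_n}=\sum_{\lambda_1\le n}c_\lambda .
$$

Let $\nu(\lambda)$ be the number of $i$ with $\lambda_i-i\ge n$. Then
$\nu(\lambda)=0$ if and only if $\lambda_1\le n$, and $\nu(\lambda)\ge2$ if and
only if $\lambda_2\ge n+2$. The only partition of size at most $2n+4$ with
$\nu\ge2$ is $\lambda=(n+2,n+2)$. For this $\lambda$, the part of $c_\lambda$
of total degree $2n+4$ is obtained by replacing $f_m$ by $-(p^m+q^m)$. It is
the character of
$$
\big(L_\lambda\otimes L_\lambda\otimes(\C^2)^{\otimes(2n+4)}\otimes\sgn
\big)^{\Sy_{2n+4}}.
$$
Since $\lambda$ has two rows, $L_\lambda$ embeds in $(\C^2)^{\otimes(2n+4)}$.
So this space embeds in $\wedge^{2n+4}(\C^2\otimes\C^2\otimes\C^2)$, which is
zero for $n\ge3$. Consequently,
\begin{equation}\label{trunc}
Z_{gl_n}\equiv\sum_\lambda(1-\nu(\lambda))\,c_\lambda .
\end{equation}

We evaluate the right hand side exactly. First,
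$$
Z_\infty:=\sum_\lambda c_\lambda=\Tr F=\prod_m(1-f_m)^{-1}
=\prod_m(1-p^m)(1-q^m).
$$
Next, by the boson-fermion correspondence (see [Ka, Chapter 14]), the degree
preserving part of the operator
$$
V=\exp\Big(\sum_m\frac{w^m-1}{m}\,\pi_m\Big)
\exp\Big(\sum_m(1-w^{-m})\frac{\partial}{\partial\pi_m}\Big)
$$
multiplies $s_\lambda$ by the Laurent polynomial
$\varepsilon_\lambda(w)=(w-1)\sum_{i\ge1}w^{\lambda_i-i}$. If
$\varepsilon_\lambda=\sum_a\varepsilon_{\lambda,a}w^a$, then
$\nu(\lambda)=\sum_{a>n}(a-n)\varepsilon_{\lambda,a}$.

On $\C[t]$, the operator $e^{at}e^{b\,d/dt}$ followed by the substitution
$t\mapsto ft$ has formal trace $(1-f)^{-1}\exp(abf/(1-f))$. We apply this to
each variable $\pi_m$, using $f_m/(1-f_m)=z^m-p^m-q^m$. The result is
$\sum_\lambda c_\lambda\varepsilon_\lambda(w)=\Tr(FV)=Z_\infty\,\Xi(w)$, where
\begin{align*}
\Xi(w)&=\exp\sum_m\frac{(z^m-p^m-q^m)(w^m+w^{-m}-2)}{m}\\
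&=\frac{(1-z)^2}{(1-p)^2(1-q)^2}\cdot
\frac{(1-pw)(1-qw)(1-p/w)(1-q/w)}{(1-zw)(1-z/w)} .
\end{align*}
This rational function is to be expanded on the circle $|w|=1$, for small
$p,q$. Outside the circle it has a simple pole at $w=1/z$, and it is $O(w)$ at
infinity. Hence for $a\ge2$ the coefficient of $w^a$ is $Cz^a$, where
$$
C=\lim_{w\to1/z}(1-zw)\,\Xi(w)=
\frac{(1-z)^2(1-pz)(1-qz)}{z(1-p)(1-q)(1-z^2)}.
$$
Since $\sum_{a>n}(a-n)z^a=z^{n+1}/(1-z)^2$, we obtain
$$
\sum_\lambda\nu(\lambda)c_\lambda=
Z_\infty\,z^n\,\frac{(1-pz)(1-qz)}{(1-p)(1-q)(1-z^2)}.
$$
Finally, $Z_{gl_n}=Z_{gl_1}Z_{sl_n}$, where
$Z_{gl_1}=\prod_{(a,b)\ne(0,0)}(1-p^aq^b)$, and $Z_\infty=Z_{gl_1}Z_\F$.
Dividing (\ref{trunc}) by $Z_{gl_1}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}]
Here $g=n$. We work in weight $(n+2,n+2)$, and denote by $D$ the dimension of
$\F$ in this weight.

First we compute the Euler characteristic. Modulo $p^3$ and $q^3$,
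\begin{gather*}
\frac{Z_\F}{(1-p)(1-q)}\equiv
\frac1{(1-p)(1-q)}+\frac{pq}{(1-p)^2(1-q)^2}+p^2q^2,\\
\frac{(1-pz)(1-qz)}{1-z^2}\equiv1-p^2q-pq^2+p^2q^2 .
\end{gather*}
In the first series, the coefficient of $p^2q^2$ is $1+4+1=6$, and the
coefficients of $1$, $p$, $q$ are all equal to $1$. So the coefficient of
$p^2q^2$ in the product is $6-1-1+1=5$. By Proposition \ref{euler}, the Euler
characteristic is $D-5$.

Now we bound the kernel of $\Phi$. A monomial of our weight has degree at most
$n+2$ in the $S_{ab}$. The monomials of degree greater than $n$ are
$$
S_{00}^{n+2},\qquad S_{00}^{n}S_{11},\qquad S_{00}^{n-1}S_{10}S_{01}.
$$
By Theorem \ref{edge}(iii), in degrees at most $n$ the kernel is spanned by one
element, the coefficient of $x^2y^2$ in $S(x,y)^n$. So the kernel has dimension
at most $4$, and the even cohomology has dimension at least $D-4$.

Hence the odd cohomology is nonzero. By Theorem \ref{edge}(i), it lies in
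degrees at most $2n+3$.
\end{proof}

\section{Classical Lie algebras of large rank}

Theorem \ref{large} follows by comparing two estimates. The first holds for
every $\g$.

\begin{proposition}\label{lower}
Let $s=\lfloor r/100\rfloor$. The Hilbert series of $\Phi(\F)$ is
coefficientwise at least
$$
\prod_{a,b\ge1}\frac{1-(p^aq^b)^{s+1}}{1-p^aq^b}.
$$
\end{proposition}

\begin{proof}
Introduce variables $\omega_\gamma$ of weight $\gamma\in\Z_{\ge1}^2$. To a
cycle $c$ attach the polynomial
$$
\phi(c)=\Big\langle\exp\sum_{a,b}S_{ab}\,\omega_{(a+1,b+1)},\ c\Big\rangle .
$$
In each weight, the dimension of the span of these polynomials is the dimension
of $\Phi(\F)$. Assign to $\omega_\gamma$ the size $|\gamma|^2$, and extend
additively to monomials. It suffices to show that every monomial with all
exponents at most $s$ is the unique monomial of largest size in some $\phi(c)$.

Every element of $\wedge(\h\otimes\m)$ is a cycle. For $\alpha=(a,b)$, write
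$e_\alpha=x^ay^b$. If $h\in\h$ satisfies $(h,h)=1$, then up to sign
$$
\phi(he_{\alpha_1}\wedge\dots\wedge he_{\alpha_{2m}})=
{\rm Pf}\big(\det(\alpha_i,\alpha_j)\,\omega_{\alpha_i+\alpha_j}\big).
$$
The terms of this Pfaffian correspond to perfect matchings of the $\alpha_i$.
By the parallelogram identity, the size of a term is a constant minus the sum
of $|\alpha_i-\alpha_j|^2$ over the matched pairs.

Let $\gamma_1,\dots,\gamma_m$ be distinct elements of $\Z_{\ge1}^2$ which are
congruent modulo $10$. Choose $\delta=(\delta_1,-\delta_2)$, with
$\delta_1,\delta_2\in\{1,2\}$, congruent to them modulo $2$. Take for the
$\alpha$'s the $2m$ points $\alpha_i^\pm=(\gamma_i\pm\delta)/2$. They are
nonzero, they have nonnegative integer coordinates, and
$\det(\alpha_i^+,\alpha_i^-)\ne0$. We have $|\alpha_i^+-\alpha_i^-|^2\le8$,
while two points with different indices $i$ are at squared distance at least
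$9$. So the unique monomial of largest size in the Pfaffian is
$\omega_{\gamma_1}\cdots\omega_{\gamma_m}$.

Any monomial with exponents at most $s$ is a product of at most $100s\le r$
squarefree monomials of this kind. Realize them using different members of an
orthonormal basis of $\h$, and let $c$ be the exterior product of the resulting
cycles. Then $\phi(c)$ is, up to sign, the product of the Pfaffians, and it has
the required leading monomial.
\end{proof}

\begin{proposition}\label{upper}
Let $\g$ be classical, with vector representation of dimension $N\ge256$. Then
$$
\limsup_{\beta\to0^+}\ \beta^2\log Z_\g(e^{-\beta},e^{-\beta})\le
\zeta(3)-\frac1{128N}.
$$
\end{proposition}

\begin{proof}
The integrand in (\ref{molien}) is positive for $p=q=e^{-\beta}$. The numbers
$-\beta^2f_m$ tend to $m^{-2}$ as $\beta\to0$, and they are bounded by a
constant times $m^{-2}$. So the upper limit is at most the maximum over $u\in G$
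of $-\sum_m\chi(u^m)/m^3$.

Let $\tau_m$ be the trace of $u^m$ in the vector representation. In type $A$ we
have $\chi(u^m)=|\tau_m|^2-1$. In the other types $\tau_m$ is real and
$\chi(u^m)=(\tau_m^2\pm\tau_{2m})/2$. Completing the square, we find in all
cases
$$
\sum_m\frac{\chi(u^m)}{m^3}\ \ge\
-\zeta(3)+\frac12\sum_m\frac{|\tau_m-\epsilon_m|^2}{m^3}.
$$
Here $\epsilon_m=\mp4$ for even $m$ in types $B,C,D$, and $\epsilon_m=0$
otherwise.

The Fej\'er kernel of order $2N$ is nonnegative, and its value at $1$ is $2N$.
Summing it over all ratios of eigenvalues of $u$ gives
$$
\sum_{|m|<2N}\Big(1-\frac{|m|}{2N}\Big)|\tau_m|^2\ge2N^2,
\qquad\text{hence}\qquad\sum_{0<m<2N}|\tau_m|^2\ge\frac{N^2}2 .
$$
Since $|\tau_m-\epsilon_m|^2\ge|\tau_m|^2/2-16$, it follows that
$$
\sum_{0<m<2N}|\tau_m-\epsilon_m|^2\ge N^2/4-32N\ge N^2/8 .
$$
Dividing by $2(2N)^3$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
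At $p=q=e^{-\beta}$, the logarithm of the product in Proposition \ref{lower} is
asymptotic to $\zeta(3)(1-(s+1)^{-2})\beta^{-2}$. Since $s+1>r/100$,
$$
\liminf_{\beta\to0^+}\ \beta^2\log|H^{\rm even}|_\beta\ \ge\
\zeta(3)\left(1-\frac{10^4}{r^2}\right).
$$
We have $N\le2r+1$, so for large $r$ this bound is strictly greater than the
one in Proposition \ref{upper}. Thus $Z_\g(e^{-\beta},e^{-\beta})$ is
negligible compared with $|H^{\rm even}|_\beta$ as $\beta\to0^+$. The theorem
now follows from
$$
|H^{\rm odd}|_\beta=|H^{\rm even}|_\beta-Z_\g(e^{-\beta},e^{-\beta}).
\qedhere
$$
\end{proof}

\vskip .1in
\centerline{\bf References}
\vskip .05in

[BMS] C. Bruschek, H. Mourtada and J. Schepers,
Arc spaces and the Rogers-Ramanujan identities,
Ramanujan J. 30 (2013), 9--38.

[CDSW] F. Cachazo, M. R. Douglas, N. Seiberg and E. Witten,
Chiral rings and anomalies in supersymmetric gauge theory,
hep-th/0211170.

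[CF] M. Cederwall and G. Ferretti,
The chiral ring of $D=4$, $\mathcal N=1$ SYM with exceptional gauge groups,
Fortschr. Phys. 72 (2024), arXiv:2311.12119.

[CL] C.-M. Chang and Y.-H. Lin,
Words to describe a black hole,
arXiv:2209.06728.

[D] M. Demazure,
A very simple proof of Bott's theorem,
Invent. Math. 33 (1976), 271--272.

[E] P. Etingof,
On the Cachazo-Douglas-Seiberg-Witten conjecture for simple Lie algebras, II,
math/0312452.

[EK] P. Etingof and V. Kac,
On the Cachazo-Douglas-Seiberg-Witten conjecture for simple Lie algebras,
math/0305175.

[F] B. Feigin,
On the cohomology of the Lie algebra of vector fields and of the current
algebra, Selecta Math. Soviet. 7 (1988), 49--62.

[GL] H. Garland and J. Lepowsky,
Lie algebra homology and the Macdonald-Kac formulas,
Invent. Math. 34 (1976), 37--76.

[Ka] V. Kac,
Infinite dimensional Lie algebras, third edition,
Cambridge University Press, 1990.

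[Kh] A. Z. Khan,
Lie algebra cohomology and Seiberg-Witten theory,
arXiv:2611.29713.

[KLM] T. Kibe, S. van Leuven and K. Mathieson,
Non-Coulomb $Q$-cohomology and quantum lifting,
arXiv:2610.22332.

[K1] B. Kostant,
Lie algebra cohomology and the generalized Borel-Weil theorem,
Ann. of Math. 74 (1961), 329--387.

[K2] B. Kostant,
Powers of the Euler product and commutative subalgebras of a complex simple
Lie algebra, math/0309232.

[Ku] S. Kumar,
On the Cachazo-Douglas-Seiberg-Witten conjecture for simple Lie algebras,
J. Amer. Math. Soc. 21 (2008), 797--808.

[M] S. Murthy,
Unitary matrix models, free fermion ensembles, and the giant graviton
expansion, arXiv:2202.06897.

[T1] C. Teleman,
Lie algebra cohomology and the fusion rules,
Comm. Math. Phys. 173 (1995), 265--311.

[T2] C. Teleman,
Some Hodge theory from Lie algebras,
math/0312156.

[W] E. Witten,
Chiral ring of $Sp(N)$ and $SO(N)$ supersymmetric gauge theory in four
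dimensions, hep-th/0302194.

\end{document}
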